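\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\m}{\mathbf m}

\begin{document}

\title{Ornstein--Zernike theory for fast connections in undirected first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the lower-tail rate function of first-passage percolation on $\Z^d$, $d\ge2$, with continuous weights of finite mean is analytic and strictly convex, and that its slope vanishes at the time constant. We also obtain the exact asymptotics of the large deviation probabilities and a local limit theorem for the conditioned geodesic.
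\end{abstract}

\noindent\emph{Keywords and phrases}: First-passage percolation, large deviations, local limit theorem, mass gap, multidimensional renewal process.

\section{Introduction and results}

In first-passage percolation it is exponentially unlikely that two distant sites are joined in a time smaller than the typical one by a fixed fraction. Kesten (\cite{K86} Theorem 5.2) proved that along the axes this probability has a convex rate function. Verges \cite{V} extended the result to all directions and to the whole random metric. To our knowledge it has remained open whether this rate function is smooth or strictly convex, what the correction to the exponential decay is, and how the optimal path fluctuates.

Answers are known for exactly solvable directed models in the plane. For exponential last-passage percolation the rate function is explicit \cite{Jo}. Basu and Ganguly \cite{BG} estimated the probability up to constants and showed that the conditioned geodesic has wandering exponent $1/2$, a value which they expect to be universal. A Brownian bridge limit for the directed landscape is proved in \cite{GHZ} (see also \cite{ABGS} for results on the exponential scale with general weights). In this work we answer these questions for the original undirected model, in every dimension and direction and in the whole large deviation range, with no hypothesis on the limit shape.

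We follow the scheme of the Ornstein--Zernike theory of \cite{CI} and \cite{CIV}, in the form used by Campanino and Gianfelice \cite{CG} for triple connections (see \cite{IV} for annealed polymers). A long connection is cut at break points defined by a cone condition, a mass gap is obtained by renormalization and local modification, and a local limit theorem gives the asymptotics. Two new difficulties arise here.

The first is that being a geodesic is a global property. Competing paths may backtrack and cross any hyperplane many times, so no break point splits the event into independent parts. We place the cones in space-time, require a very fast straight stretch at each break point, and expand the remaining interaction with positive weights. A different positive decoupling was introduced for Potts models in \cite{OV}.

The second is that there is no subcritical parameter. Its role is taken by the strict inequality of Proposition \ref{strict}, which we prove by inserting rare fast regions along a typical geodesic. The idea of gaining entropy from the position of a rare region comes from work on directed polymers \cite{JL}.

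We consider independent weights $\tau_b$ on the nearest-neighbour bonds of $\Z^d$, $d\ge2$. \emph{Throughout the paper their common law $\nu$ is carried by $[0,\infty)$, has no atoms and has finite mean.} The exponential law, which gives the Eden--Richardson growth model, is an example. Let $a$ be the minimum of the support of $\nu$. All paths are self-avoiding. We write $|\pi|$ for the number of bonds of a path $\pi$ and $\tau(\pi)$ for its time, that is the sum of its weights. The passage time $T(x,y)$ is the least time of a path from $x$ to $y$. It is almost surely attained by a unique path, the \emph{geodesic} (see \cite{ADH}).

Let $|x|$ and $\|x\|$ be the $\ell^1$ and the Euclidean norm, and $[x]$ the componentwise integer part. By the shape theorem \cite{CD} there is a norm $\mu$, the \emph{time constant}, such that $T(0,x)=\mu(x)+o(|x|)$ almost surely. Moreover $\E T(0,x)\ge\mu(x)$.

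For $\lambda>0$ let $Z_\lambda(x):=\E e^{-\lambda T(0,x)}$. The Harris inequality gives $Z_\lambda(x+y)\ge Z_\lambda(x)Z_\lambda(y)$. Hence
\begin{equation}
\xi_\lambda(x):=-\lim_{N\uparrow\infty}\frac1N\log Z_\lambda([Nx])
\end{equation}
exists, is convex and homogeneous of order one in $x$, and satisfies $Z_\lambda(x)\le e^{-\xi_\lambda(x)}$. It is concave in $\lambda$ by H\"older's inequality, and $\xi_\lambda\le\lambda\mu$ by Jensen's. We define
\begin{equation}
J(x,t):=\sup_{\lambda>0}\,[\xi_\lambda(x)-\lambda t],\qquad
\mathcal D:=\{(x,t)\in\R^{d}\times\R:\ a|x|<t<\mu(x)\},
\end{equation}
and denote by $H_J$ the Hessian matrix of $J$. Then we have

\begin{theorem}\label{main}
Let $d\ge2$.
\begin{itemize}
\item[(a)] $J$ is positive and real analytic on $\mathcal D$. The matrix $H_J(x,t)$ is nonnegative definite and its kernel is the line spanned by $(x,t)$. In particular $\partial_t^2J>0$. Moreover, $\partial_tJ(x,t)\to0$ as $t\uparrow\mu(x)$.
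\item[(b)] There is a positive real analytic function $\Psi$ on $\mathcal D$, homogeneous of order zero, such that, as $x\to\infty$ in $\Z^d$,
\begin{equation}\label{asym}
\P[T(0,x)\le t]=\frac{\Psi(x,t)}{(2\pi\|x\|)^{d/2}}\,e^{-J(x,t)}\,(1+o(1)),
\end{equation}
uniformly for $(x,t)/\|x\|$ in compact subsets of $\mathcal D$.
\end{itemize}
\end{theorem}

Given $(x,t)\in\mathcal D$, let $\P_N:=\P[\,\cdot\mid T(0,[Nx])\le Nt]$. Let $\gamma_N$ be the geodesic from $0$ to $[Nx]$, and $\gamma_N(s)$ the last of its sites reached by time $s$. For $y\in\R^d$ put
\begin{equation}
\mathsf H(y):=\min_{\sigma\in\R}\ (y,\sigma)\cdot H_J(x,t)(y,\sigma).
\end{equation}

\begin{theorem}\label{geo}
Let $(x,t)\in\mathcal D$ and $N\to\infty$.
\begin{itemize}
\item[(a)] There is a positive real analytic function $\Phi$ on $\mathcal D$ such that, for $u\in(0,1)$ and $y\in\R^d$,
\[
\P_N\big[\,[uNx+\sqrt Ny]\in\gamma_N\big]=\frac{\Phi(x,t)}{(2\pi u(1-u)N)^{\frac{d-1}2}}\exp\Big[-\frac{\mathsf H(y)}{2u(1-u)}\Big](1+o(1)).
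\]
\item[(b)] Under $\P_N$ the process $N^{-1/2}(\gamma_N(uNt)-uNx)$, $u\in[0,1]$, converges in law to the $d$-dimensional Brownian bridge with diffusion matrix $(\nabla_x^2J(x,t))^{-1}$.
\item[(c)] $|\gamma_N|/N$ converges in $\P_N$-probability to a constant which is analytic in $(x,t)$.
\end{itemize}
\end{theorem}

\begin{remark}
By (\ref{asym}), $J$ is the rate function of \cite{K86} and \cite{V}. The set $\mathcal D$ is the whole range where the rate is positive and finite, and by (\ref{ab}) it contains points over every $x\ne0$. The proof also shows that the unit ball of each norm $\xi_\lambda$ has an analytic boundary of positive Gaussian curvature. Laws with atoms and deviations of size $o(|x|)$ are not treated here.
\end{remark}

\section{Sharp asymptotics}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Preliminary results}

\begin{lemma}\label{count}
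For every $A>0$ there is $\eta\in(0,1)$ such that, for all $m\ge1$, the probability that some path from $0$ with $m$ bonds has time at most $(a+\eta)m$ does not exceed $e^{-Am}$.
\end{lemma}

\begin{proof}
The probability is at most $(2d\,e\,\E e^{-(\tau_b-a)/\eta})^m$. The expectation tends to $0$ with $\eta$, because $\nu(\{a\})=0$.
\end{proof}

Taking $A=\lambda(a+1)$ we get $Z_\lambda(x)\le Ce^{-\lambda(a+\eta)|x|}$. A single shortest lattice path gives a bound in the other direction, so that
\begin{equation}\label{ab}
\lambda a|x|<\xi_\lambda(x)\le-|x|\log\E e^{-\lambda\tau_b},\qquad x\neq0.
\end{equation}
Thus $\xi_\lambda$ is a norm, $\mu(x)>a|x|$, and $\xi_\lambda(x)/\lambda\to a|x|$ as $\lambda\to\infty$.

We use the following result of Damron and Kubota (\cite{DK} Theorem 2.1). If $\nu(\{0\})<p_c$ and the minimum of $d$ independent weights has a finite second moment, then $\P[T(0,x)\le\E T(0,x)-s]\le e^{-cs^2/|x|}$ for all $s\ge0$. The moment condition holds here, since $\P[\tau_b>s]^d\le s^{-1}\E\tau_b\,\P[\tau_b>s]$. Therefore
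\begin{equation}\label{dk}
\P[T(0,x)\le\mu(x)-s]\le e^{-cs^2/|x|},\qquad
\lambda\mu(x)-C\lambda^2|x|\le\xi_\lambda(x)\le\lambda\mu(x),
\end{equation}
the second statement following from the first by integration.

We also need the BK inequality in functional form. The proof is that of \cite{BK}.

\begin{lemma}\label{bk}
Let $\mathcal P_1,\dots,\mathcal P_k$ be finite sets of paths. For $\pi\in\mathcal P_i$ let $\phi_i(\pi)\ge0$ be a bounded nonincreasing function of $\tau(\pi)$. Then
\[
\E\max\prod_i\phi_i(\pi_i)\le\prod_i\E\max_{\pi\in\mathcal P_i}\phi_i(\pi),
\]
where the first maximum is over bond-disjoint $\pi_i\in\mathcal P_i$.
\end{lemma}

\begin{proof}
One bond $b$ at a time, give each index $i$ its own independent copy of $\tau_b$. At most one of the paths uses $b$. So, with the other weights frozen, the maximum has the form $\max\{c,\psi_1(\tau_b),\dots,\psi_k(\tau_b)\}$ with nonincreasing $\psi_i$. The events $\{\psi_i(\tau_b)>s\}$ are nested, hence passing to independent copies increases the maximum stochastically. When all bonds have been treated, drop the disjointness constraint.
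\end{proof}

\begin{proposition}\label{strict}
For all $\lambda>0$ and $x\ne0$, $\xi_\lambda(x)<\lambda\mu(x)$.
\end{proposition}

\begin{proof}
Suppose that equality holds for some $\lambda$ and $x$. Since $\xi_\lambda$ is convex and at most $\lambda$ on $\mathbf U:=\{\mu\le1\}$, we have $\xi_\lambda(y)=\lambda$ at some extreme point $y$ of $\mathbf U$. Let $\lambda_*$ be the largest $\lambda$ with $\xi_\lambda(y)=\lambda$. It is finite by (\ref{ab}). By Markov's inequality,
\begin{equation}\label{corner}
\P[T(0,[Ny])\le N-s]\le Ce^{-\lambda_*s}\qquad\text{for all }N,s.
\end{equation}
Fix $\delta\in(0,\frac14)$ with $\delta(1+4\lambda_*)<\lambda_*/(2d)$, and put $\lambda':=\lambda_*+\delta$. Below, $\ell$ is large and fixed, and $m\to\infty$. Constants do not depend on $\ell$ or $m$.

\emph{Step 1: a rare pattern.} Since $\xi_{\lambda'}(y)<\lambda'$, the quantity $\E e^{\lambda'(\ell-T(0,[\ell y]))}$ grows exponentially in $\ell$. Hence there is $\varepsilon>0$ such that, for every large $\ell$, some $s\in[\varepsilon\ell,\ell]$ satisfies
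\[
\P[T(0,[\ell y])\le\ell-s]\ge e^{-\lambda's}.
\]
Indeed, otherwise the expectation would be at most $e^{\lambda'\varepsilon\ell}+\lambda'\ell$.

Let $W:=\{w\in\Z^d:\mu(w-[\ell y])\le\delta s\}$. Take $\eta$ from Lemma \ref{count} with $A=\lambda'+1$, and let $B:=2/\eta$. Let $\Pi_v$ be the event that, for every $w\in W$, some path from $v$ to $v+w$ has at most $B\ell$ bonds and time at most $\ell-s+2\delta s$. Put $p:=\P[\Pi_v]$.

By the shape theorem, with probability at least $\frac12$ all points of $W$ are within time $2\delta s$ of $[\ell y]$. The Harris inequality and Lemma \ref{count} then give the first of the bounds
\begin{equation}\label{pp}
\tfrac14e^{-\lambda's}\le p\le Ce^{-\lambda_*s/2},
\end{equation}
and (\ref{corner}) gives the second. Let $n:=[e^{\lambda_*s/(2d)}]$, so that $n^dp\le C$, and let $N:=mn$.

\emph{Step 2: the typical geodesic.} Let $\gamma$ be the geodesic from $0$ to $[Ny]$. Tile $\Z^d$ by cubes of side $n$. We claim that the following hold with probability tending to one.
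\begin{itemize}
\item[(i)] $\tau(\gamma)\le N+\delta ms$ and $|\gamma|\le BN$.
\item[(ii)] There is a set $\mathcal V$ of at least $N/(C\ell^{d+1})$ sites at mutual distances larger than $2B\ell$. They are the initial points of bond-disjoint pieces of $\gamma$, each with displacement in $W$ and time at least $\ell-\delta s$.
\item[(iii)] $\gamma$ lies in a connected union $\mathcal A\ni0$ of at most $Cm$ cubes, and $X_{\mathcal A}:=\sum_{v\in\mathcal A}1_{\Pi_v}\le C\ell^dm$.
\end{itemize}
Property (i) follows from the shape theorem and Lemma \ref{count}.

For (ii), let $u_0=0$, and let $u_{k+1}$ be the first site of $\gamma$ after $u_k$ with $\mu(u_{k+1}-u_k)\ge\ell$. On (i) this defines $M\le CN/\ell$ pieces. Let $\theta\in(0,\delta\varepsilon)$ be small and independent of $\ell$. Call a piece fast if its time is less than $(1-\theta)\ell$. By Lemma \ref{bk} and (\ref{dk}), the probability that (i) holds and more than $\theta N/\ell$ pieces are fast is at most $(C\ell^d)^{CN/\ell}e^{-c\theta^3N}$. This tends to $0$ if $\ell$ is large.

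Outside this event, (i) gives $M\ell\le(1+C\theta)N$, and the triangle inequality gives $M\ell\ge(1-\theta)N$. So the vectors $(u_{k+1}-u_k)/\ell$ lie in $(1+\theta)\mathbf U$, and their average is within $C\theta$ of $y$. The only probability measure on $\mathbf U$ with barycentre $y$ is the point mass. By compactness, if $\theta$ is small, at least half of these vectors are within $\mu$-distance $\delta\varepsilon/2$ of $y$. Hence at least $N/(4\ell)$ pieces are not fast and have displacement in $W$. Thinning their initial points gives $\mathcal V$.

For (iii), a path with at most $BN$ bonds meets at most $Cm$ cubes, and there are at most $C^m$ possible sets $\mathcal A$. Split $\Z^d$ into $\chi\le C\ell^d$ classes, within each of which the events $\Pi_v$ are independent. H\"older's inequality gives $\E e^{X_{\mathcal A}/\chi}\le e^{2p|\mathcal A|}\le C^m$. A union bound over $\mathcal A$ proves the claim.

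\emph{Step 3: insertion.} The event $\Pi_v$ is decreasing. By the Harris inequality and Strassen's theorem, there is a random operation which lowers the weights within distance $B\ell$ of $v$ and turns their law into the law conditioned on $\Pi_v$. Let $V$ be a set of $m$ sites at mutual distances larger than $2B\ell$, and let $\tau^V$ be obtained by applying this operation independently at each $v\in V$. Then $\tau^V$ has law $\P[\,\cdot\mid\bigcap_{v\in V}\Pi_v]$, and the conditioning event has probability $p^m$.

Suppose that (i)--(iii) hold and $V\subset\mathcal V$. Replacing the $m$ corresponding pieces of $\gamma$, we see that $\tau^V$ belongs to
\[
\Omega:=\{T(0,[Ny])\le N-(1-4\delta)ms\}.
\]
Also $X_{\mathcal A}(\tau^V)\le C\ell^dm$, because new patterns can appear only within distance $2B\ell$ of $V$. There are at least $(|\mathcal V|/m)^m$ such sets $V$. Therefore
\begin{align*}
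\frac12\Big(\frac n{C\ell^{d+1}}\Big)^m
&\le\sum_{\mathcal A}\sum_{V\subset\mathcal A}\P[\tau^V\in\Omega,\ X_{\mathcal A}(\tau^V)\le C\ell^dm]\\
&\le p^{-m}\sum_{\mathcal A}\E\Big[\binom{X_{\mathcal A}}m;\ \Omega,\ X_{\mathcal A}\le C\ell^dm\Big]
\le p^{-m}(C\ell^d)^m\,\P[\Omega].
\end{align*}
Insert (\ref{corner}) and (\ref{pp}), take $m$-th roots and let $m\to\infty$. We obtain $n\le C\ell^{2d+1}e^{\delta(1+4\lambda_*)s}$. Since $s\ge\varepsilon\ell$, for large $\ell$ this contradicts the choice of $n$ and $\delta$.
\end{proof}

We now introduce the polar bodies
\begin{equation}
\mathbf K^\lambda:=\{h\in\R^d:\ h\cdot x\le\xi_\lambda(x)\ \text{for all }x\}.
\end{equation}
Until the end of subsection \ref{ren} we fix $\lambda>0$ and $h\in\partial\mathbf K^\lambda$, and constants may depend on them. Let $H:=\max_i|h_i|$, and let $\mathbf e$ be a unit lattice vector with $h\cdot\mathbf e=H$. By (\ref{ab}) and $\mu(\mathbf e)\le\E\tau_b$,
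\begin{equation}\label{H}
\lambda a<H\le\lambda\E\tau_b.
\end{equation}
The \emph{gain} of a path $\pi$ from $u$ to $v$ is
\[
g(\pi):=h\cdot(v-u)-\lambda\tau(\pi).
\]
It is additive, it is at most $H|\pi|$, and
\begin{equation}\label{one}
\E\max_{\pi:0\to x}e^{g(\pi)}=e^{h\cdot x}Z_\lambda(x)\le1.
\end{equation}

\begin{lemma}\label{neg}
There is $\kappa\in(0,H-\lambda a)$ such that, for all $m$,
\begin{equation}\label{half}
\sum_x\E\max_{\pi:0\to x,\ |\pi|=m}e^{g(\pi)/2}\le Ce^{-2\kappa m}.
\end{equation}
The probability that some path starting at a given site has gain at least $s$ is at most $Ce^{-s/2}$, and with positive probability no such path has positive gain. The same holds for paths ending at a given site.
\end{lemma}

\begin{proof}
For $x\ne0$ the concave function $\lambda'\mapsto\xi_{\lambda'}(x)$ starts at $0$ with slope $\mu(x)$, by (\ref{dk}). By Proposition \ref{strict} it is not linear on $[0,\lambda]$. Hence $\xi_{\lambda/2}(x)>\xi_\lambda(x)/2$, and by compactness $\xi_{\lambda/2}(x)\ge h\cdot x/2+c|x|$.

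So the term $x$ in (\ref{half}) is at most $e^{-c|x|}$. If $|x|\le\theta m$, it is also at most $e^{H\theta m/2}(e^{-\lambda\eta m/2}+e^{-m})$, by Lemma \ref{count} with $A=1$. Choosing $\theta$ and then $\kappa$ small gives (\ref{half}). The tail bound follows from Markov's inequality.

For large $m_0$, with probability at least $\frac12$ no path from the site with more than $m_0$ bonds has positive gain. By (\ref{H}), with positive probability all bonds within distance $m_0$ satisfy $\lambda\tau_b\ge H$. Both events are increasing, so their intersection has positive probability. Finally, reversing a path and reflecting it through a point preserves its displacement, which gives the last assertion.
\end{proof}

\subsection{Renewal structure of geodesics}

A \emph{weighted path} is a path $\gamma=(\gamma_0,\dots,\gamma_n)$, $\gamma_0=0$, with a weight assigned to each of its bonds. The symbol $\int d\gamma$ stands for summation over paths and integration of the weights with respect to $\nu$. We write $\gamma[i,j]$ for the piece from $\gamma_i$ to $\gamma_j$ and put
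\[
R_i:=g(\gamma[0,i])-\kappa i.
\]
The increments of $R$ are at most $H$. We disregard the null set where two of the $R_i$ coincide. For sites $u,v$, let $\mathcal S_{u,v}$ be the \emph{slab} of bonds whose midpoint $z$ satisfies $h\cdot u<h\cdot z\le h\cdot v$. We allow $u=-\infty$ and $v=\infty$.

\begin{definition}
An index $k$ is a \emph{cone point} of $\gamma$ if $R_i<R_k$ for all $i<k$ and $R_j>R_k$ for all $j>k$. If $0$ and $n$ are cone points, $\gamma$ is a \emph{bridge}, and its slab is $\mathcal S_{0,\gamma_n}$.
\end{definition}

If $k$ is a cone point, then $h\cdot(\gamma_k-\gamma_i)\ge\kappa(k-i)$ and $h\cdot(\gamma_j-\gamma_k)\ge\kappa(j-k)$ for $i<k<j$. So $\gamma[0,k]$ lies in $\mathcal S_{-\infty,\gamma_k}$ and $\gamma[k,n]$ lies in $\mathcal S_{\gamma_k,\infty}$.

\begin{definition}
Let $\gamma$ be contained in a set $\mathcal S$ of bonds, and give the bonds off $\gamma$ independent weights of law $\nu$. A \emph{shortcut} in $\mathcal S$ is a triple $(\pi,i,j)$, $i<j$, where $\pi\subset\mathcal S$ is a path from $\gamma_i$ to $\gamma_j$ with no bond in common with $\gamma$, and $\tau(\pi)<\tau(\gamma[i,j])$. We denote by $q_{\mathcal S}(\gamma)$ the probability that there is no shortcut in $\mathcal S$.
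\end{definition}

The absence of shortcuts is an increasing event. Splitting a competing path into bonds of $\gamma$ and excursions off $\gamma$, one sees that it occurs exactly when $\gamma$ is a fastest path in $\mathcal S$ between its endpoints. Hence, if $\gamma^x$ is the fastest path from $0$ to $x$ in $\mathcal S$, then for every $\phi\ge0$
\begin{equation}\label{rep}
\int_{\gamma:0\to x,\ \gamma\subset\mathcal S}\phi(\gamma)\,q_{\mathcal S}(\gamma)\,d\gamma=\E\,\phi(\gamma^x).
\end{equation}

Let $k\le k'$ be cone points. A shortcut \emph{straddles} $[k,k']$ if $\gamma[i,j]\cup\pi$ contains a bond of $\mathcal S_{-\infty,\gamma_k}$ and a bond of $\mathcal S_{\gamma_{k'},\infty}$. Its \emph{width} is then $\Delta:=\max(j,k')-\min(i,k)$.

\begin{lemma}\label{strad}
Uniformly in $\gamma,k,k'$ and $\mathcal S$:
\begin{itemize}
\item[(a)] the probability that a shortcut of width at least $\Delta_0$ straddles $[k,k']$ is at most $Ce^{-\kappa\Delta_0/8}$;
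\item[(b)] with probability at least $c$, no shortcut straddles $[k,k]$.
\end{itemize}
\end{lemma}

\begin{proof}
We show that $\pi$ has an initial or a final segment of gain at least $\kappa\Delta/2$. If $i<k$ and $j>k'$, then $g(\pi)>g(\gamma[i,j])\ge\kappa\Delta$. If $j\le k'$, then $\pi$ visits a site $z$ with $h\cdot z>h\cdot\gamma_{k'}$. The segment from $\gamma_i$ to $z$ has gain larger than
\[
h\cdot(\gamma_{k'}-\gamma_i)-\lambda\tau(\gamma[i,j])\ge g(\gamma[i,k'])\ge\kappa(k'-i).
\]
In the same way, if $i\ge k$, a final segment has gain larger than $\kappa(j-k)$. When only one of the last two cases occurs, the bound obtained is $\kappa\Delta$. When both occur, $\Delta=k'-k\le(k'-i)+(j-k)$. This proves the claim.

For given $\Delta$, the indices $i,j$ lie in $[k'-\Delta,k+\Delta]$. By Lemma \ref{neg}, width $\Delta$ occurs with probability at most $C\Delta e^{-\kappa\Delta/4}$, which gives (a).

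If $k=k'$, then $\Delta\ge\max(1,|i-k|,|j-k|)$. So for (b) it is enough that, for every $l$, no path off $\gamma$ starting or ending at $\gamma_l$ has gain at least $\kappa\max(1,|l-k|)/2$. By Lemma \ref{neg} and the Harris inequality, this has probability at least $\prod_{l\in\Z}\max(c,1-Ce^{-\kappa|l|/4})^2>0$.
\end{proof}

Let $r\ge1$ be an integer, and let $a<a_1<a_2<(H-\kappa)/\lambda$ be such that $[a,a_1]$ and $(a_1,a_2]$ have positive $\nu$-measure. Such $a_1,a_2$ exist arbitrarily close to $a$. A step in the direction $\mathbf e$ is of \emph{type 1} if its weight is in $[a,a_1]$, and of \emph{type 2} if it is in $(a_1,a_2]$. Along these steps $R$ increases by at least $H-\kappa-\lambda a_2>0$. We note that
\begin{equation}\label{pos}
q_{\mathcal S}(\gamma)>0\quad\text{if }|\gamma|=|\gamma_n|\text{ and all weights of }\gamma\text{ are at most }a_2.
\end{equation}
Indeed, long shortcuts are unlikely by Lemma \ref{count}. Short ones are impossible if all nearby bonds off $\gamma$ have weights larger than $a_2$, which has positive probability by (\ref{H}). The Harris inequality combines the two.

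\begin{definition}
A \emph{break point} is a cone point preceded by $r$ steps of type 1 and followed by $r$ steps of type 2. We consider four classes of weighted paths without break points, each with its own slab. Here $x$ is the endpoint.
\begin{itemize}
\item \emph{Inner letters} are bridges which begin with $r$ steps of type 2 and end with $r$ steps of type 1. The slab is $\mathcal S_{0,x}$.
\item \emph{Initial letters} end with $r$ steps of type 1, and their last index is a cone point. The slab is $\mathcal S_{-\infty,x}$.
\item \emph{Final letters} begin with $r$ steps of type 2, and $0$ is a cone point. The slab is $\mathcal S_{0,\infty}$.
\item \emph{Unbroken paths} satisfy no further condition. The slab is the set of all bonds.
\end{itemize}
A \emph{word} is a concatenation $w=\beta_1\cdots\beta_n$ of inner letters, except that $\beta_1$ may be initial and $\beta_n$ may be final. Its slab is the union of the translated slabs of its letters, and these are disjoint. The word is \emph{complete} if $\beta_1$ is initial and $\beta_n$ is final. We write $q$ for $q_{\mathcal S}$ when $\mathcal S$ is the slab of the argument.
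\end{definition}

Since the two types are disjoint, two break points differ by at least $2r$. It follows that every word is self-avoiding, and that its break points are exactly the junctions between its letters. Conversely, a weighted path with at least one break point is a complete word in a unique way. The slab of a complete word contains all bonds.

The \emph{span} of a shortcut $(\pi,i,j)$ of $w$ is the smallest interval $[l,l']$ such that the slab of $\beta_l\cdots\beta_{l'}$ contains $\gamma[i,j]\cup\pi$. Let $V_{l,l'}$ be the event that some shortcut has span $[l,l']$. It depends only on the bonds of that slab. A subword has no shortcut in its own slab exactly when no span is contained in its set of indices.

\begin{lemma}\label{small}
Let $\varepsilon_0:=2^{-16}$. One can choose $r,a_1,a_2$ so that $\P[V_{l,l'}]\le\varepsilon_0^{\,l'-l}$ for all words and all $l<l'$.
\end{lemma}

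\begin{proof}
Let $k$ be the last index of $\beta_l$ and $k'$ the first index of $\beta_{l'}$. A shortcut with span $[l,l']$ straddles $[k,k']$, and $\Delta\ge k'-k\ge2r(l'-l-1)$. By Lemma \ref{strad}(a), for large $r$ those with $\Delta\ge r(l'-l)$ contribute at most $\varepsilon_0^{\,l'-l}/2$.

In the remaining case $l'=l+1$ and $\Delta<r$, so $\gamma[i,j]$ is part of the straight stretch around $k$. Then $|\pi|\ge j-i$ and $\tau(\pi)<a_2(j-i)$. Hence every bond of $\pi$ has weight at most $a+r(a_2-a)$. Looking at the first bond of $\pi$, we see that this has probability at most $2d(2r+1)\,\nu([a,a+r(a_2-a)])$. This is less than $\varepsilon_0/2$ if $a_2$ is close to $a$.
\end{proof}

From now on $r,a_1,a_2$ are fixed in this way. Letters with $q=0$ can be discarded, since $q(w)\le\prod_lq(\beta_l)$. We put $\rho(w):=q(w)/\prod_lq(\beta_l)$. The Harris inequality gives
\begin{equation}\label{glue}
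1\ge\rho(w)\ge\prod_{l<l'}(1-\varepsilon_0^{\,l'-l})\ge2^{-(n-1)}.
\end{equation}

\begin{proposition}\label{fact}
There is a function $f$ on words such that $0<f(w)\le6^{-(n-1)}$ for words of $n$ letters, and
\begin{equation}\label{factor}
\rho(w)=\sum_{w=w_1\cdots w_m}\Big(\frac78\Big)^{m-1}\prod_{i=1}^mf(w_i),
\end{equation}
where the sum is over all ways of cutting $w$ into subwords.
\end{proposition}

\begin{proof}
Define $\varphi(w):=\sum_{w=w_1\cdots w_m}(-1)^{m-1}\prod_i\rho(w_i)$. Then $\varphi=1$ on letters, and by inversion $\rho(w)=\sum_{w=w_1\cdots w_m}\prod_i\varphi(w_i)$.

Let $\mathcal G$ be the increasing event that no letter has a shortcut in its own slab. Since the slabs are disjoint, $\prod_i\rho(w_i)$ is the probability, given $\mathcal G$, that no span is contained in one of the $w_i$. Say that a span $[l,l']$ covers the junctions between $\beta_l$ and $\beta_{l'}$. If in a configuration some junction is not covered, the terms with and without a cut there cancel. The event that all junctions are covered is decreasing. Hence, by the Harris inequality,
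\[
|\varphi(w)|\le2^{n-1}\,\P[\text{all junctions are covered}].
\]
Take a minimal covering family of spans and order it by left endpoints. The odd-numbered spans are pairwise disjoint, and so are the even-numbered ones. One of these two families covers at least $(n-1)/2$ junctions. A family of disjoint spans is determined by the junctions it covers, and the corresponding events $V_{l,l'}$ are independent. Lemma \ref{small} therefore gives
\[
|\varphi(w)|\le\big(4\sqrt{\varepsilon_0}\big)^{n-1}=64^{-(n-1)}.
\]

Now put $f(w):=\sum_{w=w_1\cdots w_m}8^{-(m-1)}\prod_i\varphi(w_i)$. Writing $1=\frac78+\frac18$ at each cut in the expansion of $\rho$, we get (\ref{factor}). Let $f_j:=8^{j-1}f(\beta_1\cdots\beta_j)$ and $f_0:=1$. Then $f_1=1$ and, separating the last subword,
\[
|f_j-f_{j-1}|\le\sum_{i=2}^j8^{-(i-1)}|f_{j-i}|.
\]
If all previous ratios lie in $[\frac23,\frac43]$, then $0<f_{j-i}\le2^{i-1}f_{j-1}$, and the right side is at most $f_{j-1}/3$. By induction $0<f_n\le(4/3)^{n-1}$.
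\end{proof}

By the \emph{mass} of a set of weighted paths we mean the integral of $e^{g}q$ over it.

\begin{lemma}\label{two}
The inner letters have total mass at most $2$.
\end{lemma}

\begin{proof}
Let $m_\ell$ be the mass of the inner letters with at most $\ell$ bonds. By (\ref{pos}), the initial and the final letters with $r$ bonds have positive mass. Consider the complete words formed by such letters and $j$ inner letters with at most $\ell$ bonds. By (\ref{glue}) their mass is at least $c(m_\ell/2)^j$. By (\ref{rep}) and (\ref{one}) it is at most $C(\ell j+2r)^d$. Let $j\to\infty$, and then $\ell\to\infty$.
\end{proof}

\subsection{Renormalization}\label{ren}

We now prove the mass gap. The counting in Step 3 is in the spirit of Kesten's pattern theorem \cite{K63}.

\begin{proposition}\label{gap}
There is $c>0$ such that, for each of the four classes,
\begin{equation}
\int e^{g(\gamma)+c|\gamma|+c\tau(\gamma)}q(\gamma)\,d\gamma<\infty.
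\end{equation}
\end{proposition}

\begin{proof}
Fix a class. The slab is determined by the endpoint $x$. Let $\gamma^x$ be the fastest path from $0$ to $x$ in that slab. By (\ref{rep}), the mass of a subset $\mathcal E$ of the class is $\sum_x\E[e^{g(\gamma^x)};\gamma^x\in\mathcal E]$. We first show that the paths with $n$ bonds have mass at most $Ce^{-cn}$.

\emph{Step 1: blocks.} Cut the path into blocks of $L$ bonds, the last one possibly shorter. Let $g_l$ be the gain of block $l$, and let $D_l:=(3\kappa L-g_l)_+$. The quantity
\[
e^{g_l+D_l/2}=\max\{e^{g_l},e^{(g_l+3\kappa L)/2}\}
\]
is a nonincreasing function of the time of the block. Maximize it over full blocks with given endpoints, take the expectation and sum over the displacement. By (\ref{one}) and (\ref{half}) the result is at most $CL^d$. For the last block it is at most a constant $C(L)$.

Apply Lemma \ref{bk} to each sequence of block endpoints. The paths with $\sum_lD_l>\kappa n/8$ have mass at most $C(L)(CL^d)^{n/L}e^{-\kappa n/16}$. We fix $L$ so large that this is exponentially small, and consider from now on the set $\mathcal E$ of the other paths with $n$ bonds.

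\emph{Step 2: regular points.} Let $K:=HL$. Call $k$ \emph{regular} if
\begin{equation}\label{reg}
R_k-R_i\ge\kappa(k-i)-K,\qquad R_j-R_k\ge\kappa(j-k)-K,\qquad i\le k\le j.
\end{equation}
Consider the block boundaries for which, for some $j$, the next $j$ blocks have $\sum D_l>\kappa Lj$. Covering them greedily from the left by disjoint such stretches, we see that there are at most $\sum_lD_l/(\kappa L)\le n/(8L)$ of them. The same holds with preceding blocks.

At any other boundary, the $j$ adjacent blocks on either side have total gain at least $2\kappa Lj$, for every $j$. A part of a block has gain at most $K$. So this boundary is regular. Thus, for large $n$, every path in $\mathcal E$ has at least $n/(2L)$ regular points.

Let $L_1:=\lceil K/\kappa\rceil$ and $L_2:=(HL_1+K)/\kappa$. For a regular $k\in[L_1,n-L_1]$, let $v(k)$ maximize $R$ on $[0,k-L_1]$, and let $u(k)$ minimize $R$ on $[k+L_1,n]$. From (\ref{reg}) and the bound $H$ on the increments of $R$,
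\[
k-v(k)\le L_2,\qquad u(k)-k\le L_2,\qquad R_{u(k)}\ge R_{v(k)}.
\]
In particular $h\cdot\gamma_{v(k)}<h\cdot\gamma_{u(k)}$. For each path in $\mathcal E$ we select $n_0:=\lceil cn\rceil$ regular points, at distance larger than $2L_2$ from each other and from the ends.

If $k<k'$ are selected, then $b:=\gamma[u(k),v(k')]$ is a bridge, after translation. Let $\hat b$ be $b$ preceded by $r$ steps of type 2 and followed by $r$ steps of type 1. It is a word of inner letters. We claim that it has at most $L_3$ letters, where $L_3$ is a constant.

Let $j$ be a break point of $\hat b$ which lies in $b$, at distance larger than $r+(2K+HL_2)/\kappa$ from both ends of $b$. For $i\ge v(k')$ we have
\[
R_i\ge R_{k'}-K-HL_2>R_{k'}-\kappa(k'-j)+K\ge R_j.
\]
In the same way $R_i<R_j$ for $i\le u(k)$. So $j$ would be a break point of $\gamma$, which has none. The claim follows.

Let $\mathcal B$ be the set of all bridges $b$ such that $\hat b$ has at most $L_3$ letters. A shortcut of $\hat b$ either is a shortcut of one of its three parts in the slab of that part, or straddles one of the two ends of $b$. By Lemma \ref{strad}(b) and the Harris inequality, $q(\hat b)$ is at least a constant times the product of the three values of $q$. Integrate over the weights of the added steps and use (\ref{pos}), (\ref{glue}) and Lemma \ref{two}. This gives
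\begin{equation}\label{B}
\int_{\mathcal B}e^{g(b)}q(b)\,db\le C\sum_{j\le L_3}2^j<\infty.
\end{equation}

\emph{Step 3: counting.} Let $\gamma=\gamma^x\in\mathcal E$, and choose $m$ of the selected points, $k_1<\dots<k_m$. They cut $\gamma$ into the following parts:
\begin{itemize}
\item a head $\gamma[0,v(k_1)]$ and a tail $\gamma[u(k_m),n]$;
\item $m$ connectors $\gamma[v(k_l),u(k_l)]$, each with at most $2L_2$ bonds;
\item $m-1$ bridges belonging to $\mathcal B$.
\end{itemize}
The slab of each bridge is contained in that of $\gamma$, so the bridge is the fastest path in its slab between its endpoints. The head lies in $\mathcal S_{-\infty,\gamma_{v(k_1)}}$ and the tail in $\mathcal S_{\gamma_{u(k_m)},\infty}$. These two half-spaces and the slabs of the bridges are pairwise disjoint.

In a given configuration, different choices of $x$ and of $k_1,\dots,k_m$ give different sequences of endpoints of the parts. Fix such a sequence. Bound $e^g$ by $e^{2HL_2}$ for each connector. For the head and the tail, bound it by its maximum over the paths with the same endpoints in the respective half-space. These two factors and those of the bridges are independent. Take expectations and sum over the sequences, using (\ref{one}), (\ref{rep}) and (\ref{B}). We obtain
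\[
\binom{n_0}m\int_{\mathcal E}e^{g}q\,d\gamma\le(2n+1)^{2d}C_1^m,
\]
with $C_1\ge1$ independent of $n$ and $m$. For $m=[n_0/(eC_1)]$ the binomial coefficient is at least $(eC_1)^m$. So the mass of $\mathcal E$ is exponentially small in $n$.

\emph{Step 4.} Let $A:=2(H+2)/\lambda$. On paths with $\tau(\gamma)\le A|\gamma|$ the assertion now follows by taking $c$ small. On the other paths, $g+c|\gamma|+c\tau(\gamma)\le-|\gamma|$ for $c\le\min(1,\lambda/2)$. By (\ref{rep}), the integral of $q$ over paths with $n$ bonds is at most $(2n+1)^d$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The plan is the following. Proposition \ref{fact} gives an exact renewal equation for the law of the passage time, and Proposition \ref{gap} gives exponential moments for its terms. We read the regularity of $J$ from the Laplace transform of this equation, and (\ref{asym}) from a local limit theorem for a random walk in space-time.

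Carry out the previous construction at a point $(h_0,\lambda_0)$ with $h_0\in\partial\mathbf K^{\lambda_0}$. For a set of words, consider the image of the measure $f(w)\prod_lq(\beta_l)\,dw$ under the map $w\mapsto(\text{endpoint},\tau(w))$. We define four measures on $\Z^d\times[0,\infty)$:
\begin{itemize}
\item $F$ is $\frac78$ times this image for the words of inner letters;
\item $F_-$ is $\frac78$ times the image for the words with an initial letter and no final one;
\item $F_+$ is the image for the words with a final letter and no initial one;
\item $F_0$ is the image for the complete words, plus the image of $q\,d\gamma$ on unbroken paths.
\end{itemize}
By (\ref{rep}) and (\ref{factor}),
\begin{equation}\label{renew}
\P[T(0,x)\in ds]=\Big(F_0+F_-*\sum_{n\ge0}F^{*n}*F_+\Big)(x,ds).
\end{equation}

By Lemma \ref{two} and dominated convergence, for small $c$ the integral of Proposition \ref{gap} over inner letters is at most $3$. Since $f\le6^{-(n-1)}$, the four measures, tilted by $e^{h_0\cdot x-\lambda_0s}$, have exponential moments. This remains true if the number of bonds is recorded too. So the transforms $\hat F(h,\lambda):=\int e^{h\cdot x-\lambda s}dF$, $\hat F_\pm$ and $\hat F_0$ are analytic near $(h_0,\lambda_0)$, and there
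\[
\sum_xe^{h\cdot x}Z_\lambda(x)=\hat F_0+\hat F_-\hat F_+\sum_{n\ge0}\hat F^n.
\]
The left side is finite if $h$ is interior to $\mathbf K^\lambda$, and infinite if $h\notin\mathbf K^\lambda$. Also $\hat F_\pm>0$ by (\ref{pos}), and $\hat F$ is strictly decreasing in $\lambda$. By continuity, near $(h_0,\lambda_0)$,
\begin{equation}\label{level}
h\in\mathbf K^\lambda\iff\hat F(h,\lambda)\le1,\qquad h\in\partial\mathbf K^\lambda\iff\hat F(h,\lambda)=1.
\end{equation}

For such $h\in\partial\mathbf K^\lambda$, let $Y=(X,\tau)$ have law $e^{h\cdot x-\lambda s}F$, with mean $\m$ and covariance $\Gamma$. Consider a long run of steps of type 2, followed by at most one step $\mathbf e'\perp\mathbf e$ of weight at most $a_2$, and then by a long run of steps of type 1. This is an inner letter, with $q>0$ by (\ref{pos}). So the support of $X$ contains $j\mathbf e$ and $j\mathbf e+\mathbf e'$ for all large $j$ and all unit lattice vectors $\mathbf e'\perp\mathbf e$. Moreover, the law of $\tau$ has no atoms. Consequently
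\begin{equation}\label{aper}
|\E e^{i\theta\cdot Y}|<1\qquad\text{for }\theta\notin2\pi\Z^d\times\{0\},
\end{equation}
and $\Gamma$ is positive definite. In particular, by (\ref{level}), $\partial\mathbf K^\lambda$ is analytic with positive Gaussian curvature, and so is the boundary of its polar body.

\medskip
\begin{proof}[Proof of Theorem \ref{main}(a)]
Write $\mathbf p=(h,-\lambda)$ and $\Lambda(\mathbf p):=\log\hat F(h,\lambda)$. The set $\mathbf K:=\{\mathbf p:\lambda>0,\ h\in\mathbf K^\lambda\}$ is convex, because $\xi_\lambda$ is concave in $\lambda$. For $z=(x,t)$ we have $J(z)=\sup_{\mathbf p\in\mathbf K}\mathbf p\cdot z$.

Let $z\in\mathcal D$. The ratio $\xi_\lambda(x)/\lambda$ tends to $\mu(x)>t$ as $\lambda\to0$, and to $a|x|<t$ as $\lambda\to\infty$. Hence the supremum is positive and is attained at a point with $h\in\partial\mathbf K^\lambda$. Make the construction at that point. Near it $\mathbf K=\{\Lambda\le0\}$, and the Hessian $\Gamma$ of $\Lambda$ is positive definite. So the maximizer is unique and satisfies
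\begin{equation}\label{lag}
\Lambda(\mathbf p)=0,\qquad z=n_z\nabla\Lambda(\mathbf p)=n_z\m\quad\text{for some }n_z>0.
\end{equation}
Conversely, by convexity, every nearby solution of (\ref{lag}) is a maximizer for its own $z$.

The Jacobian of (\ref{lag}) in $(\mathbf p,n_z)$ is invertible, since $\m\cdot\Gamma^{-1}\m>0$. Therefore $\mathbf p$, $n_z$ and $J=\mathbf p\cdot z$ are analytic in $z$, and $\nabla J=\mathbf p$. Differentiating (\ref{lag}) gives $\m\cdot d\mathbf p=0$ and $dz=\m\,dn_z+n_z\Gamma\,d\mathbf p$. Hence
\begin{equation}\label{hess}
v\cdot H_J(z)v=\frac{Q(v)}{n_z},\qquad Q(v):=\min_{\sigma\in\R}\,(v-\sigma\m)\cdot\Gamma^{-1}(v-\sigma\m).
\end{equation}
This identifies the kernel of $H_J$. Finally, as $t\uparrow\mu(x)$, the number $\lambda=-\partial_tJ$ decreases to a limit $\lambda_*$. If $\lambda_*>0$, then $J>0$ gives $\xi_{\lambda_*}(x)\ge\lambda_*\mu(x)$, which contradicts Proposition \ref{strict}.
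\end{proof}

Let $Y_1,Y_2,\dots$ be independent copies of $Y$, and let $U$ be the sum over $n\ge0$ of the laws of $Y_1+\dots+Y_n$. For $z\in\Z^d\times\R$ and a bounded interval $I$, write $z+I$ for $z+\{0\}\times I$. Under (\ref{aper}), Stone's local limit theorem \cite{S} states that, uniformly in $z$,
\begin{equation}\label{stone}
\P[Y_1+\dots+Y_n\in z+I]=\frac{|I|\,e^{-(z-n\m)\cdot\Gamma^{-1}(z-n\m)/2n}}{(2\pi n)^{\frac{d+1}2}\sqrt{\det\Gamma}}+o\big(n^{-\frac{d+1}2}\big).
\end{equation}
The error is uniform over compact families of exponential tilts inside the domain of $\hat F$, since the moments and the characteristic function depend continuously on the tilt.

Apply (\ref{stone}) after a further tilt by $c(z-n\m)/(n+\|z\|)$, with $c$ small. This gives
\[
\P[Y_1+\dots+Y_n\in z+[0,1]]\le Cn^{-\frac{d+1}2}\exp\Big[-\frac{c\|z-n\m\|^2}{n+\|z\|}\Big].
\]
Summing over $n$ we obtain
\begin{equation}\label{Ub}
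U(z+[0,1])\le\frac C{(1+\|z\|)^{d/2}}\exp\Big[-\frac{c\operatorname{dist}(z,\R\m)^2}{1+\|z\|}\Big].
\end{equation}
Now let $z=n\m+v$, with real $n\to\infty$ and $v=O(\sqrt n)$. By the same bound, the sums of $j$ terms with $|j-n|>A\sqrt n$ contribute to $U(z+I)$ a fraction of $n^{-d/2}$ which vanishes as $A\to\infty$. The others form, by (\ref{stone}), a Gaussian Riemann sum. Thus
\begin{equation}\label{Ua}
U(z+I)=\frac{|I|\,\Theta}{(2\pi n)^{d/2}}\,e^{-Q(v)/2n}(1+o(1)),\qquad
\Theta:=(\det\Gamma\ \m\cdot\Gamma^{-1}\m)^{-1/2}.
\end{equation}

Put $V(x,t):=\int_{s\le t}e^{\lambda(s-t)}U(x,ds)$. Approximating the exponential by step functions, we see that $V$ satisfies (\ref{Ub}), and (\ref{Ua}) with $1/\lambda$ in place of $|I|$. Convolution with a measure having exponential tails preserves (\ref{Ub}), with new constants. By dominated convergence it multiplies the asymptotics (\ref{Ua}) by the total mass of that measure.

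\medskip
\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $z=(x,t)$, let $(h,-\lambda)=\nabla J(z)$, and let $\tilde F_\pm$ be the measures $F_\pm$ tilted by $(h,\lambda)$. By (\ref{renew}),
\begin{equation}\label{tilt}
e^{h\cdot x-\lambda t}\,\P[T(0,x)\le t]=(\tilde F_-*\tilde F_+*V)(z)+O(e^{-c\|x\|}).
\end{equation}
Here $h\cdot x-\lambda t=J(z)$ and $z=n_z\m$. So (\ref{asym}) holds with
\[
\Psi(z):=\lambda^{-1}\hat F_-\hat F_+\,\Theta\,(\|x\|/n_z)^{d/2},
\]
which is positive and analytic. The estimates are uniform in a neighbourhood of each direction in $\mathcal D$, and finitely many neighbourhoods cover a compact set. The local expressions for $\Psi$ agree, since they describe the same limit.
\end{proof}

\subsection{Proof of Theorem \ref{geo}}

Fix $z=(x,t)\in\mathcal D$ and make the construction at $(h,-\lambda)=\nabla J(z)$. Put $n:=Nn_z$ and $z_N:=([Nx],Nt)=n\m+O(1)$.

The derivation of (\ref{renew}) applies to any function of the geodesic. Thus, up to an exponentially small error, $\gamma_N$ is obtained under $\P_N$ as follows. We concatenate a word from $F_-$, any number of words from $F$, and a word from $F_+$, each taken with its tilted weight. We multiply by $e^{\lambda(\tau(\gamma)-Nt)}$, restrict to endpoint $[Nx]$ and $\tau(\gamma)\le Nt$, and divide by the total weight
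\[
\mathcal N:=(\tilde F_-*\tilde F_+*V)(z_N)=\frac{\hat F_-\hat F_+\Theta}{\lambda(2\pi n)^{d/2}}(1+o(1)).
\]
There are at most $CN$ words, because $h\cdot X\ge\kappa$. The words have exponential tails and $\mathcal N$ is only polynomially small. So, with $\P_N$-probability tending to one, the lengths and times of all words, as well as $Nt-\tau(\gamma_N)$, are at most $C\log N$. Let $\bar\ell$ be the mean number of bonds of a word from $F$ under the tilted law. It is analytic in $z$.

\medskip
\begin{proof}[Proof of (a)]
Let $k:=[uNx+\sqrt Ny]$. If $k\in\gamma_N$, then $k$ lies in exactly one word as a site other than its last. Words with more than $cN$ bonds give an exponentially small contribution, so we may assume that this word is from $F$. The pairs consisting of such a word and such a marked site have total tilted weight $\bar\ell$.

Fix the marked word, its marked site and the two boundary words. The sum over all the other words is
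\[
\int U(k+O(1),ds)\,V\big(z_N-(k,s)+O(1)\big).
\]
Put $s=uNt+\sqrt N\sigma$. Use (\ref{Ua}) and (\ref{hess}) for bounded $\sigma$, and (\ref{Ub}) for the tails. The integral equals
\[
\frac{\Theta^2\sqrt N\,(1+o(1))}{\lambda(2\pi n)^d(u(1-u))^{d/2}}\int_\R\exp\Big[-\frac{(y,\sigma)\cdot H_J(z)(y,\sigma)}{2u(1-u)}\Big]d\sigma.
\]
By (\ref{Ub}) it is $O(N^{\frac12-d})$, uniformly over fixed words with at most $cN$ bonds. We can therefore sum over these words by dominated convergence, which gives the factor $\hat F_-\hat F_+\bar\ell$. Computing the Gaussian integral and dividing by $\mathcal N$, we obtain (a) with
\[
\Phi(z):=\bar\ell\,\Theta\,n_z^{-d/2}\,(\partial_t^2J(z))^{-1/2}.
\]
\end{proof}

\begin{proof}[Proof of (b) and (c)]
Let $P(x',t'):=x'-(t'/t)x$. The kernel of $P$ is $\R\m$, so $Q(v)=Pv\cdot(P\Gamma P^{T})^{-1}Pv$. By (\ref{hess}),
\[
\Sigma:=n_zP\Gamma P^{T}=(\nabla_x^2J(z))^{-1}.
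\]
Let $S_j$ be the space-time position after the word from $F_-$ and $j$ further words. We call free law the one under which $S_0$ has law $\tilde F_-/\hat F_-$ and the increments are independent copies of $Y$. For $u<1$, let $j_u$ be the first $j$ at which the time coordinate of $S_j$ is at least $uNt$.

Under the free law, Donsker's theorem and the law of large numbers show that $(PS_{j_{u'}}/\sqrt N)_{u'\le u}$ converges to a Brownian motion $B$ with diffusion matrix $\Sigma$. Under $\P_N$, with probability tending to one, $j_u$ occurs before the last word. On that event, by the Markov property, the law of $(S_j)_{j\le j_u}$ has density
\[
\mathcal N^{-1}\hat F_-\,(\tilde F_+*V)(z_N-S_{j_u})
\]
with respect to the free law. When the overshoot at $j_u$ is at most $C\log N$, this density is bounded, by (\ref{Ub}). By (\ref{Ua}) it converges in law, jointly with the process, to
\[
(1-u)^{-d/2}\exp\Big[-\frac{B_u\cdot\Sigma^{-1}B_u}{2(1-u)}\Big].
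\]
This is the density on $[0,u]$ of the Brownian bridge with respect to $B$. So we have convergence on $[0,u]$ for every $u<1$. The same argument, with the words read in reverse order, gives tightness on $[\frac12,1]$. All words have size $O(\log N)$, so the process in (b) differs from $PS_{j_u}/\sqrt N$ by $o(1)$, uniformly in $u$. This proves (b).

For (c), let $\varepsilon>0$. Under the free law, consider the event that, for some $j\le CN$, the total length or the total time of the first $j$ words deviates from its mean by more than $\varepsilon N$. By Cram\'er's bound it is exponentially unlikely. Since $\mathcal N$ is polynomially small, the same holds under $\P_N$. The total time is $Nt+O(\log N)$, so the number of words is $Nn_z+o(N)$, and $|\gamma_N|/N\to n_z\bar\ell$ in probability.
\end{proof}

\end{document}
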